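\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\zero}{\mathbf{0}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{A Short Proof of Reasonable Bounds for\\ Combinatorial Lines of Length Three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short, self-contained proof that a subset of $\{0,1,2\}^n$ with no
combinatorial line has density $O((\log\log\log n)^{-1/13})$. This implies the
theorem of Bhangale, Khot, Liu and Minzer, whose bound has four logarithms. The
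inverse theorems on which their proof rests are replaced by an elementary
argument about the top singular vector of a matrix.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Let $[3]=\{0,1,2\}$. Take a word of length $n$ over $[3]\cup\{*\}$ in which $*$
occurs, and substitute $0$, $1$ and $2$ in turn for $*$. The three resulting
points form a \emph{combinatorial line}. Hales and Jewett \cite{HJ63} proved that
a coloring of $[3]^n$ with boundedly many colors has a monochromatic line when
$n$ is large. Furstenberg and Katznelson \cite{FK89,FK91} proved the density
version, that line-free sets have density $o(1)$, and the Polymath project
\cite{Pol12} obtained the rate $O((\log^* n)^{-1/2})$. Bhangale, Khot, Liu and
Minzer \cite{BKLM} improved this to $O((\log\log\log\log n)^{-c})$, using inverse
theorems established in two companion papers \cite{csp6,csp7}.

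This paper gives a simpler proof of their theorem, which also saves one logarithm.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that, for $n\ge16$, every
$A\subseteq[3]^n$ of density at least $C(\log\log\log n)^{-1/13}$ contains a
combinatorial line.
\end{theorem}

The proof uses only elementary probability, the spectral theorem for symmetric
matrices, and the volume bound for covering a Euclidean ball.

\subsection{Connections to Earlier Proofs}

The overall plan is that of \cite{BKLM}, which adapts Shkredov's argument for
corners \cite{Shk06}. One increases the relative density of $A$ inside an
intersection of two insensitive sets, and makes those two sets pseudorandom
between increments. Such intersections were used in \cite{Pol12} as analogues of
the Cartesian products of Ajtai and Szemer\'edi \cite{AS74}. Our
Lemma~\ref{lem:count}, Lemma~\ref{lem:box}, Theorem~\ref{thm:incr} and
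Lemma~\ref{lem:unif} are shorter versions of steps in Sections 5.1, 6.1, 6.2 and 7
of \cite{BKLM}, respectively. Lemma~\ref{lem:plant} is a standard second moment
computation, and related estimates appear in \cite{Pol12,BKLM}. Viewing
configurations as triangles in a tripartite graph goes back to
\cite{RS78,Sol03}; see \cite{Cos26} for a recent use in product spaces.

Simple proofs of the density theorem for every alphabet are given in
\cite{DKT14,HKT26}, and primitive recursive bounds in \cite{She26}. These papers
do not give a bound with a fixed number of logarithms.

\subsection{Connections to Inverse Theorems for CSPs}

The hardest ingredient of \cite{BKLM} is the inverse theorem of \cite{csp6} and
its extension in \cite{csp7}. These say that a large $3$-wise or $4$-wise
correlation of a suitable kind forces correlation with a product function, after
a random restriction. The proof in \cite{csp6} goes through the swap norm, an
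average of box norms over bipartitions of the coordinates, and runs a long
induction on singular value decompositions.

Our new ingredient, Theorem~\ref{thm:quasi}, also starts from a random bipartition
and a singular vector. However, it constructs directly the subspaces that
uniformization needs, and product functions never appear. The argument combines
two classical ideas. The first, from ergodic theory, is that a compact operator
commuting with the dynamics has finite-dimensional invariant subspaces
\cite{KvN32}. The second is Shelah's pigeonhole argument on the words
$1^t0^{K-t}$ \cite{She88}. We do not recover the theorems of \cite{csp6,csp7},
which keep a constant fraction of the coordinates. We keep only a small power of
$n$, and this is enough.

\subsection{Preliminaries}

\paragraph{General notation.}
Apart from the alphabet $[3]$, we write $[m]=\{1,\dots,m\}$. Sets are identified
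with their indicator functions, and $\mu$ is the uniform measure. The word
$x[D\to k]$ is obtained from $x$ by writing the letter $k$ at all positions in
$D$. For an injection $\iota$ and a word $y$, the word $x[\iota\to y]$ is obtained
by writing $y_i$ at position $\iota(i)$ for each $i$. An expectation without a
subscript is over all random choices.

\paragraph{Subspaces.}
An \emph{$m$-dimensional subspace} is a map $V:[3]^m\to[3]^n$ in which each output
coordinate is either constant or a copy of an input coordinate, and every input
coordinate is copied at least once. We identify the image of $V$ with $[3]^m$ and
write $\mu_V(f)=\E_{y\in[3]^m}f(V(y))$. The restriction of a line-free set to a
subspace is line-free.

\paragraph{Matrices.}
A real function $M(v,w)$ on a product of two finite probability spaces acts
between their $L^2$ spaces by $(Mh)(v)=\E_wM(v,w)h(w)$. We write $M^*$ for the
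adjoint and $\|M\|$ for the operator norm, and we set
\[
\|M\|_2^2=\E_{v,w}M(v,w)^2,\qquad
\|M\|_\square^4=\E_{v,v',w,w'}M(v,w)M(v',w)M(v,w')M(v',w').
\]
These three norms are the $\ell_\infty$, $\ell_2$ and $\ell_4$ norms of the
sequence of singular values. In particular $\|M\|\le\|M\|_\square\le\|M\|_2$. For
a vector $h$, $\|h\|$ is its $L^2$ norm.

\section{Proof Outline}

\subsection{Lines as Triangles}

We keep $A$ inside a set $E_1\cap E_2$, where membership in $E_k$ depends only on
the positions of the letter $k$. We sample a line $(x^0,x^1,x^2)$ from three
independent variables $u,v,w$, so that each point depends on only two of them.
Lines thus become triangles in a tripartite graph. If the two bipartite graphs
$E_1(x^1)$ and $E_2(x^2)$ are quasirandom, then the usual box norm argument gives
an increment that is polynomial in the relative density of $A$.

\subsection{Stability as Pseudorandomness}

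Call a set \emph{stable} if its density is concentrated under every distribution
on large subspaces that covers the cube evenly. An energy increment makes $E_1$
and $E_2$ stable almost by definition. The main task is to show that stability
makes the two bipartite graphs quasirandom.

Let $M$ be the balanced adjacency matrix of one of them. Writing a short binary
word $a$ at random positions turns $M$ into a matrix $M_a$, and $M_aM_b^*$ turns
out to depend essentially only on $a-b$. If $M$ has a large singular value, with
singular vector $h$, it follows that all the vectors $M_a^*h$ lie near one space
of bounded dimension. Pigeonholing in that space gives a large subspace on which
$M_a^*h$ is nearly constant. Averaging over this subspace then causes little
cancellation, which contradicts stability.

\subsection{Choosing Parameters}

Let $\gamma_0$ be a sufficiently small absolute constant. Until the proof of
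Theorem~\ref{thm:main}, we assume
\begin{equation}\label{eq:param}
0<\gamma\le\gamma_0,\qquad n^{\gamma^3}\ge1/\gamma,\qquad
d=\lceil n^{\gamma^3}\rceil .
\end{equation}
Implied constants are absolute and do not depend on $\gamma_0$. A quantity is
\emph{negligible} if it is $O(n^{-1/200})$. By \eqref{eq:param}, each negligible
quantity that we meet is at most $\gamma^3$. For random variables, $x\approx x'$
means that their laws are at negligible total variation distance.

For initial density $2\eps$ we will take $\gamma=\exp(-\eps^{-13})$, and pass from
dimension $n$ to dimension at least $n^{\gamma^3}$ fewer than $\gamma^{-4}$ times.
This accounts for the three logarithms. In \cite{BKLM}, the loss in the inverse
theorem forces $\gamma$ to be exponentially smaller.

\section{Inductive Structure}

\begin{definition}[Rectangles]
For $k\in\{1,2\}$, a function or set on $[3]^n$ has \emph{type $k$} if it depends
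only on which positions hold the letter $k$. A \emph{rectangle} is a set
$E=E_1\cap E_2$, given together with sets $E_1,E_2$ of types $1$ and $2$.
\end{definition}

The intersection of two rectangles is a rectangle, and so is the restriction of a
rectangle to a subspace.

\begin{definition}[Stability]
A random subspace $V$ of $[3]^n$ is \emph{fair} if its dimension is always at
least $d$, and sampling $V$ and then a uniform point of $V$ gives a law within
total variation distance $\gamma^3$ of $\mu$. A set $S\subseteq[3]^n$ is
\emph{stable} if $\E(\mu_V(S)-\mu(S))^2\le\gamma^2$ for every fair $V$.
\end{definition}

\section{Moving between Measures}

\subsection{Planting a Short Word}

Every change of measure in the paper comes from the following lemma.

\begin{lemma}\label{lem:plant}
Let $\nu$ be a distribution on a finite set $\Omega$ giving each element mass at
least $p>0$. Let $\iota:[\ell]\to[m]$ be a uniformly random injection, let
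$y\in\Omega^\ell$ be a random word that may depend on $\iota$, and let
$x\sim\nu^{\otimes m}$ be independent of $(\iota,y)$. Then the laws of
$x[\iota\to y]$ and $x$ are at total variation distance at most $\ell/\sqrt{pm}$.
\end{lemma}

\begin{proof}
We may assume that $t:=\ell^2/(pm)\le1$. The density of $x[\iota\to y]$ with
respect to $\nu^{\otimes m}$ is
$\rho(z)=\E_{\iota,y}\prod_i 1_{z_{\iota(i)}=y_i}/\nu(y_i)$. Expand $\rho^2$ using
two independent copies of $(\iota,y)$, whose injections have images $I$ and $I'$.
On averaging over $z$, a coordinate in $I\cap I'$ contributes a factor of at most
$1/p$, and every other coordinate contributes $1$. Since
$\Pr[J\subseteq I']\le(\ell/m)^{|J|}$ for each fixed $J$,
\[
\E\rho(x)^2\le\E\,p^{-|I\cap I'|}\le\E\sum_{J\subseteq I\cap I'}p^{-|J|}
\le\Big(1+\frac{\ell}{pm}\Big)^{\ell}\le e^t\le1+2t.
\]
Hence the distance is $\frac12\E|\rho(x)-1|\le\frac12\sqrt{2t}\le\sqrt t$.
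\end{proof}

\subsection{Random Lines and the Expected Count}

Let $N$ be an integer with $n^{1/4}\le N\le n^{1/3}$. Define a random subspace
$\phi:[3]^N\to[3]^n$ by $\phi(y)=z[\pi\to y]$, where the word $z\in[3]^n$ and the
injection $\pi:[N]\to[n]$ are uniform and independent. By Lemma~\ref{lem:plant},
\begin{equation}\label{eq:uniform}
\phi(y)\approx\text{a uniform point of }[3]^n
\quad\text{for every random $y\in[3]^N$ independent of $\phi$.}
\end{equation}

\begin{definition}[Random line]\label{def:line}
A \emph{frame} is a pair $(\phi,\tau)$, where $\tau\in[3]^N$ is uniform and
independent of $\phi$. Let $D\subseteq[N]$ contain each element independently with
probability $2/3$, and put
\[
x^k=\phi(\tau[D\to k])\quad(k\in[3]),\qquad
u=D\cap\tau^{-1}(1),\quad v=D\cap\tau^{-1}(2),\quad w=D\cap\tau^{-1}(0).
\]
\end{definition}

The points $x^0,x^1,x^2$ form a line unless $D=\emptyset$. Given the frame, the
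sets $u,v,w$ are independent, and $x^0,x^1,x^2$ are functions of $(u,v)$, $(v,w)$,
$(u,w)$ respectively. Expectations with subscripts $u,v,w$ keep the frame fixed,
and $u',v',w'$ denote independent copies.

\begin{lemma}\label{lem:count}
For every $A\subseteq[3]^n$ there is an integer $N\in[n^{1/4},n^{1/3}]$ for which
\[ \E A(x^1)A(x^2)\ge\mu(A)^2-O(\gamma). \]
\end{lemma}

\begin{proof}
Let $m=\lceil n^{1/4}\rceil$ and $T=\lceil1/\gamma\rceil$, so that $Tm\le n^{1/3}$.
Sample $\phi,\tau,D$ with $Tm$ in place of $N$. For $j\in[T]$, obtain $z^j$ from
$\tau$ by writing $1$ on $D\cap[jm]$ and $2$ on the rest of $D$, and then applying
$\phi$. By Cauchy--Schwarz and \eqref{eq:uniform},
\[ \E\Big(\frac1T\sum_jA(z^j)\Big)^2\ge\mu(A)^2-O(\gamma). \]
The diagonal terms contribute at most $\gamma$, so
$\E A(z^i)A(z^j)\ge\mu(A)^2-O(\gamma)$ for some $i<j$.

Let $B=[jm]\setminus[im]$, and condition on the restrictions of $\pi$, $\tau$ and
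$D$ to $B$. Outside $\pi(B)$ the words $z^i$ and $z^j$ agree, and by
Lemma~\ref{lem:plant} their common part is at negligible distance from uniform.
Thus $(z^j,z^i)\approx(x^1,x^2)$, where the latter pair is sampled with $N=|B|$.
\end{proof}

\section{From Stability to Quasirandomness}

Fix $N\in[n^{1/4},n^{1/3}]$ and a rectangle $E_1\cap E_2$, and let
$\delta_k=\mu(E_k)$. The points $x^0$ and $x^2$ have the same $1$'s, and the points
$x^0$ and $x^1$ have the same $2$'s. So for a given frame we may write
\begin{align*}
X(u)&=E_1(x^0)=E_1(x^2), & \Gamma_1(v,w)&=E_1(x^1),\\
Y(v)&=E_2(x^0)=E_2(x^1), & \Gamma_2(u,w)&=E_2(x^2).
\end{align*}

\begin{theorem}\label{thm:quasi}
If $E_1$ and $E_2$ are stable, then each of
\[
|\E_uX(u)-\delta_1|,\qquad|\E_vY(v)-\delta_2|,\qquad
\|\Gamma_1-\delta_1\|,\qquad\|\Gamma_2-\delta_2\|
\]
has expectation $O(\gamma)$ over the frame. Here $\delta_k$ is subtracted from
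every entry of $\Gamma_k$.
\end{theorem}

By the symmetry between the letters $1$ and $2$, it suffices to treat $E_1$. Put
$g=E_1-\delta_1$ and $M=\Gamma_1-\delta_1$, so that
$M(v,w)=g(\phi(\tau[v\cup w\to1]))$. Set
\[ K=\lceil n^{1/100}\rceil,\qquad\ell=dK\le n^{1/50},\qquad\eta=n^{-1/40}. \]
Then $\ell/\sqrt N\le\eta^4$, and $\ell\eta$ is negligible.

\subsection{Approximate Shift Invariance}

Let $\iota:[\ell]\to[N]$ be a uniform injection, independent of the frame, with
image $I$. For $y\in[3]^\ell$ define
\[ M_y(v,w)=g\big(\phi(\tau[v\cup w\to1][\iota\to y])\big), \]
where $v$ and $w$ are now the random subsets, with inclusion probability $2/3$, of
$\tau^{-1}(2)\setminus I$ and $\tau^{-1}(0)\setminus I$. All these matrices are
determined by
\[ \xi:=(\phi,\ \iota,\ \tau|_{[N]\setminus I}), \]
and $M_y$ depends on $y$ only through the positions of its $1$'s. We write $\zero$
and $\one$ for constant words.

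\begin{lemma}\label{lem:shift}
For all fixed $a,b,a',b'\in\{0,1\}^\ell$ with $a-b=a'-b'$ in $\mathbb Z^\ell$,
\[
\E\|M_aM_b^*-M_{a'}M_{b'}^*\|=O(\eta^2)\qquad\text{and}\qquad
\E\|M_a^*M_b-M_{a'}^*M_{b'}\|=O(\eta^2).
\]
\end{lemma}

\begin{proof}
In the inner product associated with $\|\cdot\|_2$,
\begin{equation}\label{eq:inner}
\langle M_aM_b^*,M_{a'}M_{b'}^*\rangle
=\E_{v,v',w,w'}M_a(v,w)M_b(v',w)M_{a'}(v,w')M_{b'}(v',w').
\end{equation}
The corresponding expression for $\|M\|_\square^4$ evaluates $g\circ\phi$ at the
four words
\[
\tau[v\cup w\to1],\quad\tau[v'\cup w\to1],\quad
\tau[v\cup w'\to1],\quad\tau[v'\cup w'\to1].
\]
Change every $2$ in them to $0$, which does not affect $g\circ\phi$, and write them
as the rows of a $4\times N$ array. With $\tau$ random, its columns are i.i.d. The
possible columns are $(s,t,s,t)$ and $(s,s,t,t)$ for $s,t\in\{0,1\}$, and each has
probability at least $2/27$. These are exactly the binary solutions of
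$c_1-c_2=c_3-c_4$, so they include every column $(a_i,b_i,a'_i,b'_i)$.

Planting these $\ell$ columns along $\iota$ produces the four words in
\eqref{eq:inner}. By Lemma~\ref{lem:plant}, the expectation of \eqref{eq:inner} is
therefore $\E\|M\|_\square^4+O(\eta^4)$. The same holds for the quadruples
$(a,b,a,b)$ and $(a',b',a',b')$. Expanding the square gives
$\E\|M_aM_b^*-M_{a'}M_{b'}^*\|_2^2=O(\eta^4)$, which implies the first bound. The
second follows by exchanging the roles of $v$ and $w$.
\end{proof}

We now choose $\sigma$, $h$ and $L$ as functions of $\xi$. If
$\|M_\one\|\ge\gamma$, let $\sigma=\|M_\one\|$ and let $h$ be a unit vector with
$M_\one M_\one^*h=\sigma^2h$. Otherwise let $\sigma=0$ and $h=0$. Let $L$ be the
span of the eigenvectors of $M_\one^*M_\one$ with eigenvalue at least $\gamma^2/2$.
This operator has trace $\|M_\one\|_2^2\le1$, so $\dim L\le2/\gamma^2$. Finally put
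$h_y=M_y^*h$, and note that $\|h_y\|\le1$ and $\|h_\one\|=\sigma$.

\begin{lemma}\label{lem:vectors}
For all fixed $a,b,a',b'\in\{0,1\}^\ell$ with $a-b=a'-b'$, each of
\[
\big|\|h_a\|-\sigma\big|,\qquad
\big|\|h_a-h_b\|-\|h_{a'}-h_{b'}\|\big|,\qquad\dist(h_a,L)
\]
has expectation $O(\eta)$.
\end{lemma}

\begin{proof}
We have $\langle h_a,h_b\rangle=\langle h,M_aM_b^*h\rangle$. So by
Lemma~\ref{lem:shift}, both $\|h_a\|^2-\|h_\one\|^2$ and
$\|h_a-h_b\|^2-\|h_{a'}-h_{b'}\|^2$ have expected absolute value $O(\eta^2)$. The
first two claims follow, since $|s-t|^2\le|s^2-t^2|$ for $s,t\ge0$.

For the third, Lemma~\ref{lem:shift} shows that the vector
\[
M_\one^*M_\one h_a-\sigma^2h_a
=(M_\one^*M_\one-M_a^*M_a)h_a+M_a^*(M_aM_a^*-M_\one M_\one^*)h
\]
has expected norm $O(\eta^2)$. Its norm is at least $(\gamma^2/2)\dist(h_a,L)$,
because either $h=0$, or $\sigma^2$ exceeds every eigenvalue of $M_\one^*M_\one$ on
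$L^\perp$ by at least $\gamma^2/2$. Since $\eta\le\gamma^2$, the claim follows.
\end{proof}

\subsection{Building a Biased Subspace}

\begin{lemma}\label{lem:subspace}
There is a random $d$-dimensional subspace $W$ of $[3]^\ell$, generated from $\xi$
and fresh randomness, such that $\overline M:=\E_{\omega\in[3]^d}M_{W(\omega)}$
satisfies $\E\|\overline M\|_2\ge\E\|M_\one\|-O(\gamma)$.
\end{lemma}

\begin{proof}
Split $[\ell]$ into $d$ blocks of length $K$. A \emph{staircase} is a word in which
every block has the form $1^t0^{K-t}$ for some $t\in[K]$, so there are $K^d$
staircases. Let $y(i,t)$ be the staircase whose $i$th block is $1^t0^{K-t}$ and
whose other blocks are $1^K$.

Fix $\xi$. The unit ball of $\mathbb R^k$ can be covered by at most $(3/r)^k$ balls
of radius $r\le1$. So we can cover the unit ball of $L$ by at most
$(3d^2)^{2/\gamma^2}\le n^{6\gamma}\le K/d$ balls of radius $d^{-2}$. For each
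$i\in[d]$, color $t\in[K]$ by a ball containing the projection of $h_{y(i,t)}$ onto
$L$. At least $K-K/d$ pairs $s<t$ are consecutive elements of a color class. Choose
such a pair $(s_i,t_i)$ uniformly, independently for each $i$, and let the $i$th
block of $W(\omega)$ be
\[ 1^{s_i}\,\omega_i^{\,t_i-s_i}\,0^{K-t_i}. \]

Lemma~\ref{lem:vectors} concerns fixed words, whereas $W$ depends on $\xi$. To
handle this, fix $\omega\in\{0,1\}^d$. The staircase $W(\omega)$ reveals $s_i$ if
$\omega_i=0$ and $t_i$ if $\omega_i=1$. Given $\xi$, it therefore determines all the
chosen pairs, so it takes each value with conditional probability at most
$(K-K/d)^{-d}\le4K^{-d}$. Hence, for any nonnegative functions $Z_a$ of $\xi$
indexed by the staircases,
\begin{equation}\label{eq:transfer}
\E Z_{W(\omega)}\le4\max_a\E Z_a.
\end{equation}
Taking $Z_a=|\|h_a\|-\sigma|$ gives $\E\|h_{W(\zero)}\|\ge\E\sigma-O(\eta)$.

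Next fix $i$. Let $a,b$ be staircases that agree outside block $i$, where they have
$s$ and $t$ ones respectively, and put $a'=y(i,s)$ and $b'=y(i,t)$. Then
$a-b=a'-b'$, so by Lemma~\ref{lem:vectors},
\[
Z_{a,b}:=\big|\|h_a-h_b\|-\|h_{a'}-h_{b'}\|\big|+\dist(h_{a'},L)+\dist(h_{b'},L)
\]
has expectation $O(\eta)$. If $s$ and $t$ have the same color, then
$\|h_a-h_b\|\le2d^{-2}+Z_{a,b}$. Apply \eqref{eq:transfer} with
$Z_a=\sum_bZ_{a,b}$, a sum of $K$ terms. For $\omega,\omega'\in\{0,1\}^d$ differing
only in coordinate $i$, we get
\[ \E\|h_{W(\omega)}-h_{W(\omega')}\|\le2d^{-2}+O(K\eta). \]
Changing one coordinate at a time now gives
$\E\|h_{W(\omega)}-h_{W(\zero)}\|\le2/d+O(\ell\eta)=O(\gamma)$ for every
$\omega\in\{0,1\}^d$. The same holds for every $\omega\in[3]^d$, since replacing
$2$'s by $0$'s does not change $M_y$. Therefore
\[
\E\|\overline M\|_2\ge\E\|\overline M^*h\|
=\E\big\|\E_\omega h_{W(\omega)}\big\|\ge\E\sigma-O(\gamma).
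\]
Since $\sigma\ge\|M_\one\|-\gamma$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quasi}]
We begin with $X$. Let $V$ consist of the points $\phi(y)$ for which $y$ agrees
with $\tau$ outside $\tau^{-1}(1)$. Each element of $\tau^{-1}(1)$ avoids $u$ with
probability $1/3$, so $\E_uX(u)=\mu_V(E_1)$. The event $|\tau^{-1}(1)|\ge d$ fails
with negligible probability, and conditioned on this event $V$ is fair by
\eqref{eq:uniform}. Stability gives $\E|\E_uX(u)-\delta_1|=O(\gamma)$.

We turn to $M$. Let $W$ be as in Lemma~\ref{lem:subspace}, and put
$\tau'=\tau[\iota\to\zero]$. Using fresh randomness, generate $x\in[3]^N$ as
follows. If $\tau'_j=1$ then $x_j=1$. Otherwise $x_j$ is $0,1,2$ with probabilities
$\frac16,\frac23,\frac16$, independently for each $j$. Consider the
$d$-dimensional subspace
\[ U(\omega)=\phi\big(x[\iota\to W(\omega)]\big). \]
Outside $I$, the $1$'s of $x$ are distributed like those of $\tau[v\cup w\to1]$.
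Hence
\[ \E(\mu_U(E_1)-\delta_1)^2=\E\|\overline M\|_2^2. \]

We claim that $U$ is fair. Take $\omega\in[3]^d$ uniform, and condition on $\phi$
and $\tau'$. By symmetry, $\iota$ is then a uniform injection into
$R=\{j:\tau'_j=0\}$. Also, $x$ is then independent of $(\iota,W(\omega))$, its
coordinates are independent, and those in $R$ are identically distributed. Since
$|R|\ge N/4$ except with negligible probability, Lemma~\ref{lem:plant} applied on
$R$ gives $U(\omega)\approx\phi(x)$. Without the conditioning, $x$ is independent
of $\phi$, so the claim follows from \eqref{eq:uniform}.

Stability now gives $\E\|\overline M\|_2\le\gamma$, and so
$\E\|M_\one\|=O(\gamma)$ by Lemma~\ref{lem:subspace}. Finally, $M_\one$ is the
matrix $M$ of the frame $(\phi,\tau[\iota\to\one])$, and
$(\phi,\tau[\iota\to\one])\approx(\phi,\tau)$ by Lemma~\ref{lem:plant}. Thus
$\E\|M\|=O(\gamma)$.
\end{proof}

\section{Density Increment}\label{sec:incr}

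Throughout this section, $E=E_1\cap E_2$ is a rectangle with $E_1$ and $E_2$
stable, and $A\subseteq E$ is line-free with $\mu(A)^{13}\ge\gamma$. Write
\[ \delta=\mu(E),\qquad\alpha=\mu(A)/\delta,\qquad f=A-\alpha E. \]
Then $|f|\le1$, $\mu(f)=0$, and $f$ vanishes outside $E$. Moreover
$\gamma\le\gamma_0^{1/13}(\alpha\delta)^{12}$, so every $O(\gamma)$ error below is
less than $(\alpha\delta)^{12}/20$.

Fix $N$ as in Lemma~\ref{lem:count}. For a function $G$ on $[3]^n$ and a given
frame, we write $G(u,v)$ for $G(x^0)$. For example, $E(u,v)=X(u)Y(v)$. By
Theorem~\ref{thm:quasi}, $\E|\E_{u,v}E(u,v)-\delta_1\delta_2|=O(\gamma)$. Together
with \eqref{eq:uniform}, this gives
\begin{equation}\label{eq:delta}
\delta=\delta_1\delta_2+O(\gamma)\qquad\text{and}\qquad
\E\big|\E_{u,v}E(u,v)-\delta\big|=O(\gamma).
\end{equation}

\subsection{Obtaining a Large Box Norm}

\begin{lemma}\label{lem:box}
The matrix $f(u,v)$ satisfies $\E\|f\|_\square^4\ge\alpha^{12}\delta^2/2$.
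\end{lemma}

\begin{proof}
If $x^1,x^2\in A$ then $x^0\in E$. If also $D\ne\emptyset$, then $x^0\notin A$, and
so $f(x^0)=-\alpha$. By Lemma~\ref{lem:count},
\[ \Lambda:=\E f(x^0)A(x^1)A(x^2)\le-\alpha^3\delta^2+O(\gamma). \]

Fix the frame and $w$, and put
\[
F(u,v)=f(u,v)\Gamma_2(u,w)\Gamma_1(v,w),\qquad
p=\E_uX(u)\Gamma_2(u,w),\qquad q=\E_vY(v)\Gamma_1(v,w).
\]
As $A\subseteq E$, we may replace $f$ by $F$ in $\Lambda$. For the same reason,
$A(x^2)$ is a function of $u$ with squared norm at most $p$, and $A(x^1)$ is a
function of $v$ with squared norm at most $q$. Thus
\[ |\E_{u,v}f(x^0)A(x^1)A(x^2)|\le\|F\|\sqrt{pq}\le\|F\|_\square\sqrt{pq}. \]
We have $\E_w|p-\delta_2\E_uX(u)|\le\|\Gamma_2-\delta_2\|$, so
$\E|p-\delta|=O(\gamma)$ by Theorem~\ref{thm:quasi} and \eqref{eq:delta}. Likewise
$\E|q-\delta|=O(\gamma)$. Since $p,q,\|F\|_\square\in[0,1]$, Jensen's inequality
gives
\[ \Lambda^4\le\delta^4\,\E\|F\|_\square^4+O(\gamma). \]

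Now expand
\[
\E\|F\|_\square^4=\E\big[f(u,v)f(u,v')f(u',v)f(u',v')\,
\Gamma_2(u,w)\Gamma_2(u',w)\Gamma_1(v,w)\Gamma_1(v',w)\big].
\]
No factor other than $\Gamma_2(u,w)$ involves both $u$ and $w$. Replacing it by
$\delta_2$ therefore changes the expectation by at most
$\E\|\Gamma_2-\delta_2\|=O(\gamma)$. Treating the other three factors $\Gamma_k$ in
the same way, we get $\E\|F\|_\square^4=\delta^2\,\E\|f\|_\square^4+O(\gamma)$.
Altogether $\alpha^{12}\delta^8\le\delta^6\,\E\|f\|_\square^4+O(\gamma)$, and the
lemma follows.
\end{proof}

\subsection{From the Box Norm to a Denser Rectangle}

\begin{theorem}\label{thm:incr}
Under the assumptions of this section, let $\theta=\alpha^{12}/20$. There are a
$d$-dimensional subspace $V$ and a rectangle $E'$ in $V$ such that
\[ \mu_V(A\cap E')\ge(\alpha+\theta)\mu_V(E')+\theta\delta. \]
\end{theorem}

\begin{proof}
Suppose not. For every $d$-dimensional $V$ and every rectangle $Q$ in $V$, taking
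$E'=E\cap Q$ shows that $\mu_V(fQ)\le\theta(\mu_V(E)+\delta)$. Put
$G=4\theta(E+\delta)-f$, so that $|G|\le2$ and $\mu(G)=8\theta\delta$. We claim that
\begin{equation}\label{eq:cut}
\mu_V(fb_1b_2)\le\mu_V(G)
\end{equation}
for all $[-1,1]$-valued functions $b_1,b_2$ on $V$ of types $1$ and $2$. By
bilinearity it suffices to consider $\pm1$-valued functions. Then
$b_1b_2=2Q_++2Q_--1$, where $Q_\pm$ is the rectangle $\{b_1=b_2=\pm1\}$, and
\eqref{eq:cut} follows.

The expression $\|f\|_\square^4$ evaluates $f\circ\phi$ at the four words
\[
\tau[u\cup v\to0],\quad\tau[u\cup v'\to0],\quad
\tau[u'\cup v\to0],\quad\tau[u'\cup v'\to0].
\]
With $\tau$ random, these are the rows of an array with i.i.d.\ columns. Every
possible column has probability at least $1/27$, and among them are
\[ c_0=(0,0,0,0),\qquad c_1=(1,1,0,0),\qquad c_2=(2,0,2,0). \]
For a uniform $y\in[3]^d$, plant the columns $c_{y_1},\dots,c_{y_d}$ along a
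uniform injection $[d]\to[N]$, and then apply $\phi$ to each row. Call the
resulting points $V(y),z_1(y),z_2(y),z_3$.

Fix all the randomness except $y$. Then $V$ is a $d$-dimensional subspace, the
function $f(z_k(y))$ has type $k$ for $k=1,2$, and $z_3$ does not depend on $y$.
Consequently
\[ \E_y\,f(V(y))f(z_1(y))f(z_2(y))f(z_3)\le\E_y\,G(V(y))E(z_3). \]
Indeed, both sides vanish if $z_3\notin E$, and otherwise this is \eqref{eq:cut}
with the constant $f(z_3)$ absorbed into $b_1$. Take expectations, and use
Lemma~\ref{lem:plant} to undo the planting on both sides. By \eqref{eq:delta} and
then \eqref{eq:uniform},
\[
\E\|f\|_\square^4\le\E\big[G(u,v)E(u',v')\big]+O(\gamma)
=\delta\,\E G(x^0)+O(\gamma)=8\theta\delta^2+O(\gamma).
\]
Since $8\theta=\frac25\alpha^{12}$, this contradicts Lemma~\ref{lem:box}.
\end{proof}

\section{Uniformization}

It remains to make $E_1$ and $E_2$ stable before each increment.

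\begin{lemma}\label{lem:unif}
Let $E=E_1\cap E_2$ be a rectangle, let $A\subseteq E$, and let $\beta\in[0,1]$.
For a subspace $V$ put
\[ \Psi(V)=\mu_V(A)-\beta\mu_V(E)+5\gamma\big(\mu_V(E_1)^2+\mu_V(E_2)^2\big). \]
If $E_1$ or $E_2$ is not stable, then $\Psi(V)\ge\Psi([3]^n)+2\gamma^3$ for some
subspace $V$ of dimension at least $d$.
\end{lemma}

\begin{proof}
Let $V$ be a fair random subspace witnessing the failure of stability. Every set
$S$ satisfies $|\E\mu_V(S)-\mu(S)|\le\gamma^3$, and hence
\[ \E\mu_V(S)^2\ge\mu(S)^2-2\gamma^3+\E(\mu_V(S)-\mu(S))^2. \]
It follows that
$\E\Psi(V)-\Psi([3]^n)\ge-2\gamma^3+5\gamma(\gamma^2-4\gamma^3)\ge2\gamma^3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Define $\eps$ by $\log\log\log n=5\eps^{-13}$. By taking $C$ large, we may assume
that $\mu(A)\ge2\eps$, and that $\eps$ is smaller than any given absolute constant,
since otherwise the statement is vacuous. Suppose that $A$ is line-free, and set
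\[
\gamma=\exp(-\eps^{-13}),\qquad\theta_0=\eps^{12}/20,\qquad
\beta_j=\eps+j\theta_0,\qquad\kappa_j=\eps(\theta_0/2)^j.
\]
For $j\le1/\theta_0$ we have $\log(1/\kappa_j)=O(\eps^{-12}\log(1/\eps))$, and so
$\gamma\le(\kappa_j/20)^{13}$.

At the start of round $j$ we have a line-free subset $A$ of a rectangle $E$ in some
cube, with
\begin{equation}\label{eq:round}
\mu(A)\ge\beta_j\mu(E)+\kappa_j.
\end{equation}
For $j=0$ this holds with $E_1=E_2=[3]^n$. Note that \eqref{eq:round} forces
$\beta_j<1$, and hence $j<1/\theta_0$. Assume for the moment that \eqref{eq:param}
holds in every cube we meet, with $d$ defined from the dimension of that cube.

While $E_1$ or $E_2$ is not stable, apply Lemma~\ref{lem:unif} with
$\beta=\beta_j$ and restrict all sets to the subspace it gives. The value of $\Psi$
is initially positive and never exceeds $2$, so this stops within $\gamma^{-3}$
steps. As $\Psi$ has not decreased, we then have
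\[ \mu(A)-\beta_j\mu(E)\ge\kappa_j-10\gamma\ge\kappa_j/2. \]
The assumptions of Section~\ref{sec:incr} now hold, with $\alpha\ge\beta_j\ge\eps$
and $\delta\ge\mu(A)\ge\kappa_j/2$. Theorem~\ref{thm:incr} gives a subspace in which
$A\cap E'$ and $E'$ satisfy \eqref{eq:round} for $j+1$. So we reach round
$\lceil1/\theta_0\rceil$, which is a contradiction.

Finally we verify \eqref{eq:param}. We pass to a subspace at most
$\lceil1/\theta_0\rceil(\gamma^{-3}+1)\le\gamma^{-4}-1$ times, and each time the
logarithm of the dimension is multiplied by at least $\gamma^3$. Since
$\log\log n=\gamma^{-5}$, every dimension $m$ that occurs satisfies
\[
\gamma^3\log m\ge\gamma^{3\gamma^{-4}}\log n
=\exp\big(\gamma^{-5}-3\gamma^{-4}\log(1/\gamma)\big)\ge\log(1/\gamma).
\]
That is, $m^{\gamma^3}\ge1/\gamma$, as required.
\end{proof}

\end{document}
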